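\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{deff}{Definition}[section]
\newtheorem{teo}[deff]{Theorem}
\newtheorem{lema}[deff]{Lemma}
\newtheorem{cor}[deff]{Corollary}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{fact}[deff]{Fact}
\newtheorem*{teoC}{Comparison Theorem}
\newtheorem*{teoA}{Arc Criterion}
\theoremstyle{definition}
\newtheorem{nota}[deff]{Notation}
\newtheorem{obs}[deff]{Observation}
\newtheorem{ejem}[deff]{Example}

\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bd}{\operatorname{bd}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}

\title{The parametrized Hauptvermutung in o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

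\begin{document}
\maketitle

\begin{abstract}
Fix an o-minimal expansion of a real closed field. For every compact polyhedron, we prove that the inclusion of the simplicial group of PL homeomorphisms in that of definable homeomorphisms is a homotopy equivalence. Hence the homotopy type of the space of homeomorphisms between two locally closed definable sets does not depend on the structure, as Grothendieck predicted in the \emph{Esquisse d'un programme}. It also follows that a definable bundle with compact fibre over a compact polyhedron comes from a unique PL bundle.
\end{abstract}

\section{Introduction}

Let $\cR$ be an o-minimal expansion of a real closed field $R$. Compact definable sets can be triangulated, and one would like to know how much of their topology is thereby reduced to piecewise linear (PL) topology. Baro's normal triangulations \cite{Ba} lead to the answer for homotopy classes of maps: they do not depend on $\cR$ \cite{BO}. For a single homeomorphism the answer is the o-minimal Hauptvermutung, due to Shiota and Yokoi \cite{SY} in the real semialgebraic and subanalytic cases and to Shiota \cite{Sh1} in general.

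Grothendieck asked for more. The ``comparison theorem'' that he proposed in \cite[\S5]{Gr} (see also \cite{AJP}) says that all tame theories give the same $\infty$-isotopic category. That is, the simplicial set of tame homeomorphisms between two tame spaces should keep its homotopy type when the theory is enlarged. This is a statement about families with any number of parameters. Shiota's theorems cover single homeomorphisms and functions to $R$, that is, one parameter \cite[\S2]{Sh2}. With more parameters the method is not available, because definable maps to $R^2$ cannot in general be triangulated. Shiota showed that definable microbundles are stably PL, and he raised the possibility that every definable fibre bundle between compact polyhedra is isomorphic to a PL bundle \cite[\S2]{Sh2}.

Here we prove that the spaces of PL and of definable homeomorphisms between compact polyhedra are homotopy equivalent (Theorem \ref{teo:main}). The polyhedra may be singular and may carry marked subsets, and $R$ need not be archimedean. We deduce Grothendieck's comparison theorem for homeomorphisms of locally closed sets (Corollary \ref{cor:groth}) and a positive answer to Shiota's question, with uniqueness (Corollary \ref{cor:bundles}). As far as we know, these results are new even for real semialgebraic sets. We do not treat sets that are not locally closed, nor the variants for other kinds of maps that Grothendieck also mentions.

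The proof is an induction on the number $k$ of parameters. We cut the target along a level set of a PL function. If the cut keeps a constant position relative to a triangulation of the source, the family stays in one double coset, and the problem drops to $k-1$ parameters. No single level need work, even locally, but finitely many levels suffice. To show this we prove that a proper definable map is a bundle as soon as it is trivial along arcs (Theorem \ref{teo:arc}). The case $k=0$ is Shiota's theorem, which we use and do not reprove. Describing families of homeomorphisms through cell structures and the Alexander trick is also the theme of Mn\"ev's work on PL bundles \cite{Mn}, which proceeds by fragmentation instead of cutting.

Section \ref{s2} contains the definitions and the main statements. Section \ref{s3} collects facts on cones and collars. The arc criterion is proved in section \ref{s4} and applied to level sets in section \ref{s5}. Sections \ref{s6} and \ref{s7} contain the comparison theorem and its consequences. Our general references are \cite{vdD} for o-minimality and \cite{RS} for PL topology.

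\section{Definitions and examples}\label{s2}

\begin{nota}
Definable means definable in $\cR$ with parameters. Maps are continuous only when we say so. \emph{Compact} means closed and bounded. We put $I=[0,1]\subset R$, and a \emph{path} is a continuous definable map on $I$. A \emph{polyhedron} is a finite union of closed simplices in some $R^n$. The elementary constructions of PL topology (subdivisions, cones, making a map simplicial) are valid over $R$. For a definable map $g$ between compact subsets of $R^n$ we put $\|g\|=\sup|g(x)-x|$.
\end{nota}

\begin{deff}
A \textbf{coloured set} is a definable set with a definable map to a finite set of colours. An \textbf{isomorphism} is a definable homeomorphism preserving colours. A \textbf{coloured polyhedron} is a polyhedron whose colouring is constant on the open simplices of some linear triangulation.
\end{deff}

Colours are a way of marking finitely many subsets. A product $B\times X$ is coloured through $X$ unless we say otherwise.

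\begin{deff}
For coloured sets $X,Y$, let $\Iso^{\df}(X,Y)$ be the simplicial set whose $k$-simplices are the isomorphisms
$$\Delta^k\times X\to\Delta^k\times Y,\qquad (u,x)\mapsto(u,h_u(x)),$$
where $\Delta^k$ is the standard closed simplex over $R$. For coloured polyhedra, $\Iso^{\PL}(X,Y)$ consists of those isomorphisms which are PL. For $c\in\{\PL,\df\}$ we write $G^c(X)$ for the simplicial group $\Iso^c(X,X)$.
\end{deff}

\begin{deff}
A \textbf{family} over a definable set $B$ is a coloured set $E$ which is closed in $B\times[-a,a]^n$ for some $a\in R$. Its fibres are denoted by $E_u$. A \textbf{frame} over $N\subset B$ is a definable map $g:N\times F\to R^n$, with $F$ a compact coloured set, such that each $g_u$ is an isomorphism $F\to E_u$. The family is \textbf{trivial} over $N$ if it has a continuous frame over $N$, and \textbf{PL trivial} if all these data can be taken PL. It is \textbf{locally trivial} if it is trivial over each member of a finite definable open cover of $B$.
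\end{deff}

Up to homeomorphism, families are the definably proper maps. We say that a frame is continuous at $b$ if $g_u\to g_b$ uniformly as $u\to b$. Since fibres are compact, this kind of continuity is preserved by composites and inverses.

\begin{deff}
Let $X$ be a coloured polyhedron, $\varphi:B\times X\to R$ a continuous definable function and $A\subset R$ a finite set. The family $X[\varphi,A]$ is $B\times X$, where the colour of $(u,x)$ consists of the colour of $x$ and the signs of $\varphi(u,x)-r$ for $r\in A$. If $A=\{r\}$ we write $X[\varphi,r]$.
\end{deff}

\begin{ejem}
Let $X=I$ and $B=\{0\le u_2\le u_1\le1\}$. Put $\varphi(0,x)=x$ and, for $u\neq0$,
$$\varphi(u,x)=x+2\max(0,\,u_1-|x-u_2/u_1|).$$
This function is continuous. For each $r\in(0,1)$ there are parameters $u$ arbitrarily near $0$ for which $\varphi(u,\cdot)$ takes the value $r$ three times. So no $X[\varphi,r]$ with $r\in(0,1)$ is trivial near $0$. This is why several levels have to be used at once.
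\end{ejem}

The following two theorems are proved in sections \ref{s4} and \ref{s6}.

\begin{teoA}
A family $E$ over $B$ is locally trivial if and only if, for every path $\gamma$ in $B$, the pullback $\gamma^*E$ is trivial near $0$.
\end{teoA}

\begin{teoC}
For all coloured polyhedra $X$ and $Y$, the inclusion $\Iso^{\PL}(X,Y)\to\Iso^{\df}(X,Y)$ is a homotopy equivalence.
\end{teoC}

\section{Cones and collars}\label{s3}

This section contains what we need about zero and one parameters. The arguments are classical once the following results are granted.

\begin{fact}\label{fact}
\begin{enumerate}
\item[a)] {\rm\cite[Theorem 4.3, Proposition 5.1]{Ba}} Let $K$ be a closed simplicial complex and $S_1,\dots,S_l\subset|K|$ definable. There are a subdivision $K'$ and a definable homeomorphism $\beta$ of $|K|$, mapping each open simplex of $K$ onto itself, such that each $\beta^{-1}(S_i)$ is a union of open simplices of $K'$.
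\item[b)] {\rm\cite[Theorem 1.1]{Sh1}} Definably homeomorphic polyhedra are PL homeomorphic.
\item[c)] {\rm\cite[Theorem 4.5]{Cos}} If $W$ is a compact coloured set and $f:W\to R$ is continuous and definable, there is an isomorphism $\psi$ from a coloured polyhedron onto $W$ such that $f\psi$ is PL.
\end{enumerate}
\end{fact}

From \cite{vdD} we freely use definable choice, curve selection, shrinking of finite open covers, partitions of unity, and the piecewise continuity of fibrewise continuous maps (Chapter 6). We also use that a relatively closed definable subset is a definable neighbourhood retract (Chapter 8), and Hardt's trivialization theorem with distinguished subsets (Chapter 9).

Call a coloured polyhedron \emph{conical} if it is a union of cones $D_i=v_i*L_i$, $i=1,\dots,m$, such that:
\begin{itemize}
\item $L_i=D_i\cap(D_1\cup\dots\cup D_{i-1})$, and $D_i$ and $L_i$ are unions of colour classes;
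\item for $x\in D_i$, the colour is constant on the open segment $(v_i,x)$ and depends only on the colour of $x$. Here $(v_i,v_i)=\{v_i\}$.
\end{itemize}
For example, a complex coloured by its open simplices is conical.

\begin{lema}[Alexander trick]\label{alex}
If $X$ is conical, then $G^{\PL}(X)$ and $G^{\df}(X)$ are contractible.
\end{lema}
\begin{proof}
Let $k\geq1$ and let an automorphism of $\partial\Delta^k\times X$ over $\partial\Delta^k$ be given. The set $\Delta^k\times D_i$ is the cone on $(\partial\Delta^k\times D_i)\cup(\Delta^k\times L_i)$ with vertex $(o,v_i)$, where $o$ is the barycentre of $\Delta^k$. Extend over these sets in turn by coning. This preserves the projection to $\Delta^k$, the colours and the property of being PL.
\end{proof}

The next statement is also due to Shiota \cite[\S2]{Sh2}. We derive it from Fact \ref{fact} for convenience.

\begin{lema}\label{haupt}
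Every isomorphism $h:X\to Y$ of coloured polyhedra is joined in $\Iso^{\df}(X,Y)$ to a PL isomorphism.
\end{lema}
\begin{proof}
Let $K$ and $L$ triangulate $X$ and $Y$ compatibly with the colours. Take $\beta$ from Fact \ref{fact}a) for the preimages under $h$ of the simplices of $L$, and put $g=h\beta$. For each closed simplex $\tau$ of $L$, the polyhedron $g^{-1}(\tau)$ is a PL ball by Fact \ref{fact}b). Its boundary is $g^{-1}(\partial\tau)$, by the invariance of o-minimal local homology. Coning gives, by induction on dimension, a PL homeomorphism $f:Y\to X$ with $f(\tau)=g^{-1}(\tau)$ for all $\tau$. Now $\beta$ and $gf$ preserve the open simplices of $K$ and $L$ respectively. By Lemma \ref{alex} both are joined to the identity, so $h$ is joined to $f^{-1}$.
\end{proof}

Let $W$ be a compact coloured set and $W_0$ a closed definable subset. Attach $[-1,0]\times W_0$ to $W$ along $\{0\}\times W_0$, and call the result $W^+$. We say that $W_0$ is \emph{collared} if the pairs $(W,W_0)$ and $(W^+,\{-1\}\times W_0)$ are isomorphic. This depends only on the isomorphism type of $(W,W_0)$.

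\begin{lema}\label{collar}
A family $W$ over $I$ is trivial near $0$ if and only if its fibre $W_0$ is collared.
\end{lema}
\begin{proof}
If $W$ is trivial over $[0,\varepsilon]$, stretch this interval onto $[-1,\varepsilon]$.

Conversely, by Fact \ref{fact}c) we may assume that $W$ is a coloured polyhedron and that its projection $t:W\to I$ is PL. By Lemma \ref{haupt} the isomorphism of pairs can be taken PL. It provides a PL function $t':W\to I$ which vanishes exactly on $W_0$ and is trivial over $[0,1/2]$. Triangulate $W$, compatibly with the colours, so that $t$ and $t'$ are affine on simplices. Let $\varepsilon>0$ be smaller than $1/2$ and than all their nonzero values at vertices.

Form two derived subdivisions. A simplex which meets $W_0$ without lying in it is starred at an interior point where $t=\varepsilon$ in the first, and where $t'=\varepsilon$ in the second. The other simplices are starred at their barycentres. The canonical simplicial isomorphism between the two subdivisions preserves colours. It maps $\{t<\varepsilon\}$ onto $\{t'<\varepsilon\}$ and there carries $t$ to $t'$. So $t$ is trivial near $0$.
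\end{proof}

\begin{lema}\label{simplex}
Let $E$ be a family over a closed simplex $\Delta$.
\begin{enumerate}
\item[a)] If $E$ is locally trivial, then it is trivial.
\item[b)] If $E$ is a coloured polyhedron and is PL trivial over some neighbourhood of each point, then it is PL trivial.
\end{enumerate}
\end{lema}
\begin{proof}
Suppose that a hyperplane cuts a convex polytope into two halves over which $E$ is trivial. The second half retracts by a PL map onto the common face. Correcting the second frame by the transition function composed with this retraction, we get a continuous frame over the polytope. Any subdivision of $\Delta$ is refined by a hyperplane arrangement. By induction on the number of hyperplanes, it suffices in either category to have triviality over each closed simplex of a subdivision.

In a), shrink the open cover to a closed one and apply Fact \ref{fact}a) to its members. Then $\beta^*E$ is trivial, and so is $E$.

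In b), make $E\to\Delta$ simplicial, compatibly with the colours. Each derived subdivision of the base lifts to a derived subdivision of $E$ for which the projection is simplicial, and any two such lifted projections are simplicially isomorphic. The star of a given vertex is arbitrarily small in a suitable derived subdivision. Hence $E$ is PL trivial over the star of that vertex in the barycentric subdivision. Every simplex of that subdivision lies in such a star.
\end{proof}

\section{The arc criterion}\label{s4}

We first show that a family is locally trivial when nearby fibres are related by small isomorphisms of bounded complexity. This is a definable analogue of the theorem of Dyer and Hamstrom on completely regular maps \cite{DH}. We then obtain such isomorphisms from arcs.

\begin{lema}\label{extend}
Let $E$ be locally trivial over $N$, and let $D\subset N$ be definable and closed. Every continuous frame $g$ over $D$ extends continuously to a neighbourhood of $D$.
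\end{lema}
\begin{proof}
If $f$ is a continuous frame over $N$ and $\pi$ is a neighbourhood retraction onto $D$, take $f_uf_{\pi u}^{-1}g_{\pi u}$. In general, cover $N$ by finitely many closed sets $N_i$ over which $E$ is trivial. For each $i$ in turn, extend the frame from its current closed domain $D'$ to the union of $D'$ and a closed neighbourhood of $D'\cap N_i$ in $N_i$.
\end{proof}

\begin{lema}\label{repair}
Let $E$ be a family over $N$, locally trivial over $N\setminus S$, where $S$ is definable and closed in $N$. Let $g$ be a frame over $N$ which is continuous at each point of $S$. Then $g|_S$ extends to a continuous frame over a neighbourhood of $S$.
\end{lema}
\begin{proof}
We may assume $\emptyset\ne S\ne N$, and we use induction on $\dim(N\setminus S)$. Choose a closed definable $D\supset S$ such that $\dim(D\setminus S)<\dim(N\setminus S)$ and $g$ is continuous on $N\setminus D$. By induction, after shrinking $N$ around $S$, there is a continuous frame $g'$ over $D$ extending $g|_S$.

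By Lemma \ref{extend}, $g'$ extends from $D\setminus S$ to an open neighbourhood $W$ of $D\setminus S$ in $N\setminus S$. Shrink $W$ so that it has a retraction $\pi$ onto $D\setminus S$ and
$$|u-\pi u|+\sup_x|g'_u(x)-g'_{\pi u}(x)|<\dist(u,S)\qquad(u\in W).$$
Then $g'$ is continuous on $W\cup S$. Let $D_1\subset W\cup S$ be the union of $S$ and a closed neighbourhood of $D\setminus S$ in $N\setminus S$. It is closed in $N$.

The frame $g$ is continuous on $M=(N\setminus D)\cup S$. The automorphisms $k_u=g_u^{-1}g'_u$ depend continuously on $u\in D_1\cap M$. By a retraction, extend $k$ to an open neighbourhood $O$ of $D_1\cap M$ in $M$. Take $g'$ over $D_1$ and $gk$ over $O$. These agree on the overlap, and $D_1\cup O$ is a neighbourhood of $S$ in $N$. The resulting frame equals $g'$ near each point of $D\setminus S$ and $gk$ near each point of $O\setminus S$. At points of $S$ both pieces are continuous.
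\end{proof}

\begin{lema}\label{dh}
Let $E$ be a family over $B$. Suppose that $\cH$ is a definable family of maps with this property: for all $b\in B$ and $\varepsilon>0$, and all $u\in B$ near enough to $b$, it contains an isomorphism $h:E_b\to E_u$ with $\|h\|\le\varepsilon$. Then $E$ is locally trivial.
\end{lema}
\begin{proof}
Add the maps $h'h^{-1}$ to $\cH$. Let $d(v,u)$ be the infimum of $\|h\|$ over the isomorphisms $h:E_v\to E_u$ in $\cH$. Then $d(v,u)\to0$ as $v,u\to b$.

Triangulate a Hardt partition of $B$, and list the open simplices $S_1,S_2,\dots$ by decreasing dimension. Each $U_j=S_1\cup\dots\cup S_j$ is open in $B$. Suppose that $E$ is locally trivial over $U_{j-1}$. Let $f$ be a continuous frame over $S_j$, and let $\pi:N\to S_j$ be a retraction of an open neighbourhood in $U_j$ on which $d(\pi u,u)$ is finite. Choose definably isomorphisms $h_u:E_{\pi u}\to E_u$ with
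$$\|h_u\|\le d(\pi u,u)+|u-\pi u|,$$
taking $h_u=\id$ on $S_j$. The frame $h_uf_{\pi u}$ is continuous at each point of $S_j$. By Lemma \ref{repair}, $E$ is trivial over a neighbourhood of $S_j$, and so it is locally trivial over $U_j$.
\end{proof}

\begin{lema}\label{monotone}
Let $T\subset R^p\times R$ be compact and definable. Let $F:T\to R$ be continuous, definable and strictly increasing in the last variable, with $|F(w,z)-z|\le\varepsilon$. Then $F$ has a continuous definable extension to $R^{p+1}$ which satisfies the same bound and is an increasing homeomorphism on each vertical line.
\end{lema}
\begin{proof}
Assume $T\neq\emptyset$. By compactness there is a continuous nondecreasing definable $\omega$ with $\omega(0)=0$ such that
$$F(w,z)\le F(w',z')+\omega\bigl(|w-w'|+\max(z-z',0)\bigr)$$
for all $(w,z),(w',z')\in T$. As in McShane's formula, take the minimum of the right side over $(w',z')\in T$, and truncate it to $[z-\varepsilon,z+\varepsilon]$. This gives a continuous extension $F_1$ which is nondecreasing in $z$. In the same way, extend the inverse function $(w,F(w,z))\mapsto z$ to $F_2$. The required extension sends $(w,z)$ to the unique $\tilde z$ such that
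$$\tilde z+F_2(w,\tilde z)=z+F_1(w,z).$$
Indeed, both sides are increasing homeomorphisms in their last variable, depending continuously on $w$. On $T$ the solution is $F(w,z)$, and always $|2\tilde z-2z|\le2\varepsilon$.
\end{proof}

Let $\cR_1\preceq\cR_2$ be an elementary extension. An element of $R_2$ is \emph{infinitesimal} if its absolute value is below every positive element of $R_1$. The extension is \emph{tame} if every element bounded by an element of $R_1$ differs by an infinitesimal from some element of $R_1$, its standard part. In that case, if $T$ is $\cR_2$-definable and bounded by an element of $R_1$, then $\st(T)$ is $\cR_1$-definable \cite{MS} and $\dim\st(T)\le\dim T$ \cite[Proposition 1.10]{vdD2}. We use the same letter for an $\cR_1$-definable set and its extension to $R_2$.

The next lemma is a version of Hardt's theorem in which points move only infinitesimally.

\begin{lema}\label{inf}
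Let $\cR_1\preceq\cR_2$ be tame. Let $A^1,\dots,A^q$ be $\cR_1$-definable subsets of $R_1^m\times I\times[-a,a]^n$, where $a\in R_1$. Let $u\in R_2^m$, and let $J\subset I$ be an open interval with endpoints in $R_1$. There are a subinterval $J'$ of the same kind, an $\cR_1$-definable set $C\ni u$, and an $\cR_1$-definable function $\eta\ge0$ on $C$ with $\eta(u)$ infinitesimal, such that the following holds.

If $r\in J'\cap R_1$ and $v$ is an $\cR_2$-definable path in $C$ along which $\eta$ is infinitesimal, then there is an $\cR_2$-definable isotopy $g_s$ of $R_2^n$, with $g_0=\id$, which moves all points infinitesimally and satisfies
$$g_s(A^i_{v(0),r})=A^i_{v(s),r}\qquad\text{for all }i,s.$$
\end{lema}
\begin{proof}
We use induction on $n$. If $n=0$, choose $J'$ so that each $A^i_u$ contains it or misses it. Let $C$ be the set of parameters which behave like $u$ in this respect, and take $\eta=0$.

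Let $n>0$. Start with an $\cR_1$-definable $C\ni u$ of least dimension. Let $T$ be the closure in $C\times R_1^{1+n}$ of
$$\{(v,r,x):v\in C,\ r\in J,\ x\in\bd A^i_{v,r}\text{ for some }i\}.$$
Then $\dim T\le\dim C+n$, so $\dim T_u\le n$ by the choice of $C$. If $T_u$ is empty, shrink $C$ so that all $T_v$ are empty, and we are done. Otherwise let $L$ be the closure of $\st(T_u)$. It is $\cR_1$-definable and $\dim L\le n$. Let $\eta_0(v)$ be the largest distance from a point of $T_v$ to $L$, or $0$ if $T_v=\emptyset$. Then $\eta_0(u)$ is infinitesimal.

For all but finitely many $r$, the sets $T_{u,r}$ and $L_r$ have dimension less than $n$. Consider the pairs $(r,e)\in J\times R_2^{n-1}$ such that some line of direction $(e,1)$ meets $T_{u,r}\cup L_r$ in an infinite set. By the good directions lemma \cite[7.4.2]{vdD}, they form a set of dimension less than $n$. A definable set with empty interior cannot contain $\mathbb Q^{n-1}$, so some rational $e$ occurs with only finitely many $r$. Change coordinates linearly so that $(e,1)$ is vertical. Shrinking first $J$ and then $C$, we may assume that $L_r$ and $T_{v,r}$ meet each vertical line in a finite set, for all $v\in C$ and $r\in J$.

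Partition the image of $T$ in $C\times J\times R_1^{n-1}$ into finitely many $\cR_1$-definable sets $D^j$ as follows. Over $D^j$, the set $T$ is the union of the graphs of continuous functions $\xi^j_1<\dots<\xi^j_{l_j}$, and each $A^i$ is a union of some of these graphs and of bands between consecutive ones. Apply the induction hypothesis to the $D^j$, obtaining $J'$, $C'$ and $\eta'$. Replace $C$ by $C\cap C'$ and put $\eta=\eta_0+\eta'$.

Given $r$ and $v$, let $g'_s$ be the resulting isotopy of $R_2^{n-1}$, and write $T_s=T_{v(s),r}$. For $(y,z)\in T_0$ with $z=\xi^j_l(v(0),r,y)$, put
$$F(s,y,z)=\xi^j_l(v(s),r,g'_s(y)).$$
This is continuous in $s$, strictly increasing in $z$, and equal to $z$ when $s=0$.

\emph{Claim. $F$ is continuous on $I\times T_0$, and $F(s,y,z)-z$ is infinitesimal.}

Granting the claim, extend $F$ by Lemma \ref{monotone}, with $w=(s,y)$ and $\varepsilon=\max|F-z|$. Put $g_s(y,z)=(g'_s(y),F(s,y,z))$. This map matches the graphs and the bands, so it carries $A^i_{v(0),r}$ onto $A^i_{v(s),r}$. Then $g_sg_0^{-1}$ is the required isotopy.

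\emph{Proof of the Claim.} The set $T^*=\{(s,y,z):(g'_s(y),z)\in T_s\}$ is compact. Its fibre over $y$ is the union of the finitely many disjoint graphs of the functions $F(\cdot,y,z)$. Surround these graphs by disjoint open tubes, as thin as we please. For $y'$ near $y$, the fibre over $y'$ lies in the tubes. If $(y',z')\in T_0$ is near $(y,z)$, the graph of $F(\cdot,y',z')$ starts in the tube of $F(\cdot,y,z)$, and hence stays in it. This proves continuity.

Since $\eta_0(v(s))$ is infinitesimal and $\st g'_s(y)=\st y$, the values $\st F(s,y,z)$ all lie in the finite fibre of $L_r$ over $\st y$. By the intermediate value theorem they do not depend on $s$.
\end{proof}

\begin{prop}\label{uniform}
Let $E$ be a family over $B\times I$. Assume that in every elementary extension of $\cR$ the following holds:
\begin{itemize}
\item[$(*)$] for each path $\gamma$ in $B$ and all but finitely many $r\in I$, the family $(E_{\gamma(t),r})_t$ is trivial near $t=0$.
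\end{itemize}
Then there is a definable family of maps $\cH$ such that, for all $b\in B$ and $\varepsilon>0$, and all $v,u\in B$ near enough to $b$:
\begin{itemize}
\item[$(**)$] every closed subinterval of $I$ of length $\varepsilon$ contains an $r$ for which $\cH$ has an isomorphism $h:E_{v,r}\to E_{u,r}$ with $\|h\|\le\varepsilon$.
\end{itemize}
\end{prop}
\begin{proof}
Suppose that no $\cH$ works. For a given $\cH$, curve selection gives $b$, $\varepsilon$, germs $v(t),u(t)\to b$, and intervals $[a(t),a(t)+\varepsilon]$ violating $(**)$. For small $t$ these intervals contain a fixed interval $J$. The field of germs at $0^+$ of definable functions is a tame extension of $\cR$. Tame pairs form an elementary class, and a finite union of definable families is a definable family. So the compactness theorem provides a tame pair $\cR_1\preceq\cR_2$ with $\cR\preceq\cR_1$, data $b\in B$, $\varepsilon>0$ and $J$ over $R_1$, and points $v,u\in B$ over $R_2$ with standard part $b$, which defeat all $\cH$ at once. Every $\cR_2$-definable map belongs to some $\cR$-definable family. Thus for no $r\in J$ is there an isomorphism $h:E_{v,r}\to E_{u,r}$ in $\cR_2$ with $\|h\|\le\varepsilon$.

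We shall find a subinterval of $J$ such that, for all $r\in R_1$ in it, there is an isomorphism $E_{b,r}\to E_{u,r}$ moving points infinitesimally. Repeating the argument for $v$ inside that subinterval gives a contradiction.

Assume $u\ne b$. Apply Lemma \ref{inf} to the colour classes of $E$. We may add $|\cdot-b|$ to $\eta$, and shrink $C$ so that $C\subset B$ and $\eta$ is continuous. Put $\tau=\eta(u)>0$. By Hardt's theorem in $\cR_1$, the function $\eta$ is trivial over some interval $(0,t_0)$, say with fibre $F$. Each definably connected component of $F$ has a point over $R_1$. Hence there is an $\cR_1$-definable curve $\gamma$ in $C$, with $\eta(\gamma(t))=t$, such that $u$ is joined to $\gamma(\tau)$ by a path in $\eta^{-1}(\tau)$. For $r\in J'\cap R_1$, Lemma \ref{inf} gives an isomorphism $E_{\gamma(\tau),r}\to E_{u,r}$ moving points infinitesimally.

Since $|\gamma(t)-b|\le t$, the curve extends continuously by $\gamma(0)=b$. By $(*)$, for all but finitely many $r$ there is a continuous $\cR_1$-definable frame $f_t:E_{b,r}\to E_{\gamma(t),r}$ near $0$, with $f_0=\id$. Then $\|f_\tau\|$ is infinitesimal, and we compose the two isomorphisms.
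\end{proof}

\begin{teo}[ARC CRITERION]\label{teo:arc}
A family $E$ over $B$ is locally trivial if and only if $\gamma^*E$ is trivial near $0$ for every path $\gamma$ in $B$.
\end{teo}
\begin{proof}
Necessity is clear. For sufficiency, we first check that the hypothesis passes to elementary extensions. A path $\gamma$ in an extension belongs to an $\cR$-definable family of paths. By Hardt's theorem, the pair $(\gamma^*E,E_{\gamma(0)})$ is isomorphic to the corresponding pair for a path defined over $R$. So the fibre is collared, and Lemma \ref{collar} applies in the extension. Now apply Proposition \ref{uniform} to the family $E_{u,r}=E_u$, and then Lemma \ref{dh}.
\end{proof}

\section{Generic levels}\label{s5}

Throughout this section $X$ is a coloured polyhedron and $B$ is a polyhedron. We show that $X[\varphi,A]$ is locally trivial wherever $A$ stays away from finitely many exceptional values. We begin with the PL case.

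\begin{lema}\label{pllevels}
Let $\varphi:B\times X\to R$ be PL. There is a polyhedron $C^{\PL}\subset B\times R$ with finite fibres $C^{\PL}(b)$ such that $X[\varphi,A]$ is PL trivial near $b$ whenever $A\cap C^{\PL}(b)=\emptyset$.
\end{lema}
\begin{proof}
Cells are open convex cells here, and $p$ is the projection to $B$. Take a cell complex $\mathcal K$ on $B\times X$, compatible with the colours, on whose cells $\varphi$ is affine. It induces a complex $\mathcal K_b$ on the fibre over each $b$. Let $C^{\PL}$ be the image under $(p,\varphi)$ of the cells on which $p$ is injective. Thus $C^{\PL}(b)$ is the set of values of $\varphi$ at the vertices of $\mathcal K_b$.

Fix $b$ with $A\cap C^{\PL}(b)=\emptyset$, and put $\varphi'(u,x)=\varphi(b,x)$. Refine $\mathcal K$ by intersecting its cells with the sets $B\times e$, $e\in\mathcal K_b$. Now $\varphi'$ is also affine on cells, and $\mathcal K_b$ is unchanged. Near $b$ only cells $e$ with $b\in p(\bar e)$ occur. As $u\to b$ in $p(e)$, the polytopes $\bar e_u$ converge to $\bar e_b$, and the endpoints of $\varphi(\bar e_b)$ are not in $A$. So for $u\in p(e)$ near $b$, the sign vectors $(\sign(\varphi-r))_{r\in A}$ which occur on $e_u$ do not depend on $u$, and they are the same for $\varphi'$.

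Triangulate a small neighbourhood $N$ of $b$ compatibly with all the sets $p(e)$. For an open simplex $\sigma$ of $N$ and a sign vector $s$, consider the part of $e\cap p^{-1}(\sigma)$ where $\varphi$ has sign vector $s$. The nonempty sets of this form make up a cell complex on $N\times X$, and each projects onto its $\sigma$. The function $\varphi'$ gives a second complex with the same labels $(e,\sigma,s)$, and the labels determine the face relation. Star each cell of both complexes at a point above the barycentre of its $\sigma$. The simplicial isomorphism between the derived subdivisions commutes with $p$. It identifies $X[\varphi,A]$ over $N$ with the product family $X[\varphi',A]$.
\end{proof}

\begin{lema}\label{oneparam}
Let $\varphi:I\times X\to R$ be continuous and definable. For all but finitely many $r$, the family $X[\varphi,r]$ is trivial near $0$.
\end{lema}
\begin{proof}
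By Fact \ref{fact}c) and Lemma \ref{haupt}, there is an automorphism $\psi$ of $I\times X$ preserving $\{0\}\times X$ such that $\varphi\psi$ is PL. By Lemmas \ref{pllevels} and \ref{collar}, $\{0\}\times X$ is collared in $X[\varphi\psi,r]$ for all but finitely many $r$. Applying $\psi$, it is collared in $X[\varphi,r]$. Now use Lemma \ref{collar} again.
\end{proof}

\begin{teo}\label{levels}
Let $\varphi:B\times X\to R$ be continuous and definable. There is a definable family of finite sets $C(u)\subset R$, $u\in B$, such that for every nonempty finite $A\subset(0,1)$ and every $\delta>0$, the family $X[\varphi,A]$ is locally trivial over
$$Z_{A,\delta}=\{u\in B:\dist(A,C(u))\ge\delta\}.$$
\end{teo}
\begin{proof}
Let $E_{u,r}=X[\varphi,r]_u$. This family over $B\times I$ satisfies $(*)$, by Lemma \ref{oneparam} applied in each elementary extension. Take $\cH$ from Proposition \ref{uniform}. For $v\ne u$ put
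$$e(v,u)=|v-u|+\inf\{\varepsilon>0:(**)\text{ holds for }v,u,\varepsilon\}.$$
Then $e(v,u)\to0$ as $v,u\to b$. Let $N(v,u)$ be the set of $r\in I$ for which $\cH$ has no isomorphism $h:E_{v,r}\to E_{u,r}$ with $\|h\|\le e(v,u)$. It contains no closed interval of length $e(v,u)$. So each of its points lies within $e(v,u)$ of the finite set $\bd N(v,u)$. Put $N(u,u)=\emptyset$.

Take a cell decomposition of $B\times I$ over whose cells $E$ is trivial. Let $C_0(u)$ be the set of heights of the graph cells above $u$. For each cell $S$ of the induced decomposition of $B$, choose definably a point $\pi_S(u)\in\overline S$ nearest to $u$. Define
$$C(u)=C_0(u)\cup\bigcup_S\bd N(\pi_S(u),u).$$

Suppose first that $A=\{r\}$. Let $b\in S\cap Z_{A,\delta}$, and let $u\to b$ in $Z_{A,\delta}$. Then $v=\pi_S(u)$ tends to $b$, and eventually $v\in S$, since $S$ is locally closed. As $r\notin C_0(b)$, the points $(b,r)$ and $(v,r)$ eventually lie in one cell. The frame over that cell gives isomorphisms $E_{b,r}\to E_{v,r}$ tending to the identity. If $v\neq u$, then eventually $e(v,u)<\delta$, so $r\notin N(v,u)$, and $\cH$ has an isomorphism $h:E_{v,r}\to E_{u,r}$ with $\|h\|\le e(v,u)$. All the composites belong to one definable family, and Lemma \ref{dh} applies.

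Now let $A=\{r_1,\dots,r_m\}$, and let $\gamma$ be a path in $Z_{A,\delta}$. By Theorem \ref{teo:arc} and Lemma \ref{collar}, it suffices to show that $\{0\}\times X$ is collared in $W=\gamma^*X[\varphi,A]$. We use Connelly's method of combining collars \cite{Con}. By the first case, each $\gamma^*X[\varphi,r_i]$ has a continuous frame $f^i_t$ over some $[0,t_0]$, with $f^i_0=\id$. Put $f^i_t=\id$ for $t<0$. The open sets
$$U_i=\{x\in X:\varphi(\gamma(0),x)\neq r_j\text{ for all }j\ne i\}$$
cover $X$. Take a partition of unity $\lambda_i$ with closed supports in the $U_i$. If $t_0$ is small and $x$ is in the support of $\lambda_i$, then the colour of $(t,f^i_t(x))$ in $W^+=[-1,1]\times X$ is constant for $t\le t_0$.

Put $\mu_i=\lambda_1+\dots+\lambda_i$ and $W^i=\{(t,x):-\mu_i(x)\le t\le1\}$. Along each curve $t\mapsto(t,f^i_t(x))$, stretch $[-\mu_{i-1}(x),t_0]$ affinely onto $[-\mu_i(x),t_0]$, and leave the points with $t\ge t_0$ fixed. This is an isomorphism $W^{i-1}\to W^i$. The composite of these maps is an isomorphism $W\to W^+$ taking $\{0\}\times X$ to $\{-1\}\times X$.
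\end{proof}

\section{The comparison theorem}\label{s6}

Call a coloured polyhedron $X$ \emph{$k$-good} if $G^{\PL}(X)\to G^{\df}(X)$ is $k$-connected, that is, bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$. By Lemma \ref{haupt}, every coloured polyhedron is $0$-good. Two statements make up the induction step.

Let $P$ and $Q$ be polyhedral colourings of $X$ which refine the given one, with $(X,P)$ conical. Let $G^c(P,Q)\subset G^c(X)$ be the simplicial subset of those $h$ for which the family $\Delta^k\times X$, coloured by
$$(u,x)\mapsto\bigl(P(x),Q(h_u(x))\bigr),$$
is trivial (if $c=\df$) or PL trivial (if $c=\PL$).

\begin{lema}\label{orbits}
Suppose that $(X,Q)$ is $j$-good and, if $j>0$, that all coloured polyhedra are $(j-1)$-good. Then $G^{\PL}(P,Q)\to G^{\df}(P,Q)$ is $j$-connected.
\end{lema}
\begin{proof}
The group $\Gamma^c=G^c(X,Q)\times G^c(X,P)$ acts on $G^c(X)$ by $(a,b)h=ahb^{-1}$. Let $h\in G^c(P,Q)$, let $f$ be its first vertex, and let $b$ be a trivializing frame equal to the identity at that vertex. Then $b$ preserves $P$, and $a=hbf^{-1}$ preserves $Q$. Conversely, $b$ trivializes the family attached to $afb^{-1}$. So $G^c(P,Q)$ is the disjoint union of the $\Gamma^c$-orbits of the vertices of $G^c(X)$. The stabilizer of a vertex $f$ is isomorphic to $G^c(X_f)$, where $X_f$ is $X$ coloured by $(P,Q\circ f)$.

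Two vertices $f,f'$ are in one orbit exactly when $X_f$ and $X_{f'}$ are isomorphic in the category $c$. Indeed, an isomorphism $b:X_f\to X_{f'}$ corresponds to the element $(f'bf^{-1},b)$ of $\Gamma^c$. By Lemma \ref{haupt}, distinct PL orbits therefore lie in distinct definable orbits.

Next, every definable orbit has a PL vertex. Let $f$ be a definable vertex. By Fact \ref{fact}a), there are vertices $b$ of $G^{\df}(X,P)$ and $a$ of $G^{\df}(X,Q)$ such that the colourings $Q\circ f\circ b$ and $P\circ f^{-1}\circ a$ are polyhedral. Then $g=a^{-1}fb$ is an isomorphism between the coloured polyhedra $(X,(P,Q\circ g))$ and $(X,(P\circ g^{-1},Q))$. By Lemma \ref{haupt} there is a PL isomorphism $g'$ between them. As $g^{-1}g'$ preserves $P$, the vertex $g'$ is in the orbit of $f$.

So the orbits correspond bijectively. For each PL vertex $f$ we have a map between the fibrations
$$G^c(X_f)\longrightarrow\Gamma^c\longrightarrow\Gamma^cf,\qquad c=\PL,\ \df.$$
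It is $j$-connected on total spaces, by the hypothesis and Lemma \ref{alex}. If $j>0$, it is $(j-1)$-connected on fibres. By the exact homotopy sequences it is $j$-connected on the orbits.
\end{proof}

\begin{prop}\label{cut}
Let $k\ge1$, and suppose that all coloured polyhedra are $(k-1)$-good. Let $X$ be a coloured polyhedron and $\rho:X\to R$ a PL function. Suppose that for each $r\in(0,1)$, refining the colouring of $X$ by $\sign(\rho-r)$ gives a $k$-good polyhedron. Then $X$ is $k$-good.
\end{prop}
\begin{proof}
Write $\Delta=\Delta^k$. Let $h$ be a $k$-simplex of $G^{\df}(X)$ whose proper faces are in $G^{\PL}(X)$. We must deform it into $G^{\PL}(X)$, keeping its boundary in $G^{\PL}(X)$.

Let $P$ be the colouring by the open simplices of a triangulation compatible with the colours of $X$. For a finite $A\subset(0,1)$, let $Q_A$ be the colouring of $X$ refined by the signs of $\rho-r$, $r\in A$, and put $G^c_A=G^c(P,Q_A)$. If $A\subset A'$, then $G^c_{A'}\subset G^c_A$. By Lemma \ref{orbits},
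\begin{equation}\label{conn}
(G^{\df}_A,G^{\PL}_A)\text{ is $(k-1)$-connected, and is $k$-connected if }|A|=1.
\end{equation}
Put $\varphi(u,x)=\rho(h_u(x))$ and $E^A=(X,P)[\varphi,A]$. Take $C(u)$ from Theorem \ref{levels}. Over $\partial\Delta$, where $\varphi$ is PL, take $C^{\PL}(u)$ from Lemma \ref{pllevels}. Let $M$ bound the cardinalities of all these sets.

\emph{Choice of levels.} Take distinct $r_1,\dots,r_m\in(0,1)$ with $m>2M(k+1)$, and let $\delta>0$ be less than half the least distance between them. Let $K$ triangulate $\Delta$ compatibly with the polyhedra $\{u\in\partial\Delta:r_i\in C^{\PL}(u)\}$. Apply Fact \ref{fact}a) to $K$ and the sets $Z_{\{r_i\},\delta}$, obtaining $K'$ and $\beta$.

Say that $r_i$ is \emph{excluded at $u$} if $\beta(u)\notin Z_{\{r_i\},\delta}$, or if $u\in\partial\Delta$ and $r_i\in C^{\PL}(u)$. At most $2M$ levels are excluded at a point, and they are the same throughout each open simplex of $K'$. A closed $k$-simplex $\sigma$ of the barycentric subdivision $K''$ of $K'$ meets only $k+1$ open simplices of $K'$. So we can choose a level $r(\sigma)$ which is excluded at no point of $\sigma$.

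\emph{A new representative.} Define $\Lambda:\Delta\times I\to\Delta$ by
$$\Lambda(u,s)=(1-s)\beta(u)+su.$$
The point $\Lambda(u,s)$ lies in the same open simplex of $K$ as $u$. Give $K''\times I$ its standard ordered triangulation. The family $h_{\Lambda(u,s)}$ defines a simplicial map $H$ from it to $G^{\df}(X)$.

The restriction of $H$ to $\Delta\times\{1\}$ is a subdivision of $h$, and it represents the same relative class. To see this, triangulate a prism with $K''$ at one end and $\Delta$ at the other, and use the family $h_u$ on it. By Tarski's principle the same combinatorial triangulation exists over $\mathbb R$, so we get a homotopy of pairs in the geometric realizations. It therefore suffices to deform the restriction of $H$ to the ball
$$D=(\Delta\times\{0\})\cup(\partial\Delta\times I),\qquad\partial D=\partial\Delta\times\{1\}.$$

For a closed simplex $\omega$ of $D$, let $A(\omega)$ be the set of all $r(\sigma)$ such that $\sigma$ contains the projection of $\omega$ to $\Delta$. It is a singleton if $\dim\omega=k$, and $A(\omega')\supset A(\omega)$ for each face $\omega'$ of $\omega$. We claim that
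\begin{equation}\label{carried}
H|_\omega\in G^{\df}_{A(\omega)},\qquad\text{and}\quad H|_\omega\in G^{\PL}_{A(\omega)}\ \text{ if }\omega\subset\partial D.
\end{equation}
Write $A=A(\omega)$. If $\omega\subset\Delta\times\{0\}$, then $\Lambda(\omega)\subset Z_{A,\delta}$, and $E^A$ is locally trivial there by Theorem \ref{levels}. If $\omega\subset\partial\Delta\times I$, then
$$\Lambda(\omega)\subset\{u\in\partial\Delta:A\cap C^{\PL}(u)=\emptyset\}.$$
Over this set $E^A$ is PL trivial near each point by Lemma \ref{pllevels}, and hence locally trivial by Theorem \ref{teo:arc}. In both cases $\Lambda^*E^A$ is trivial over $\omega$, by Lemma \ref{simplex}a). If $\omega\subset\partial D$, it is PL trivial by Lemma \ref{simplex}b). This proves (\ref{carried}).

\emph{The deformation.} Pass to geometric realizations. By induction on the skeleta of $D$, we build a homotopy of $H$ which is constant on $\partial D$ and which, on each $\omega$, stays in $|G^{\df}_{A(\omega)}|$ and ends in $|G^{\PL}_{A(\omega)}|$. The homotopy already built on $\partial\omega$ satisfies these conditions for $A(\omega)$, because the sets $A(\omega')$ of the faces are larger. By (\ref{conn}), the pair $(G^{\df}_{A(\omega)},G^{\PL}_{A(\omega)})$ is $(\dim\omega)$-connected, so the homotopy extends over $\omega$. At the end all of $D$ is mapped into $|G^{\PL}(X)|$.
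\end{proof}

\begin{teo}[COMPARISON THEOREM]\label{teo:main}
For all coloured polyhedra $X$ and $Y$, the inclusion $\Iso^{\PL}(X,Y)\to\Iso^{\df}(X,Y)$ is a homotopy equivalence.
\end{teo}
\begin{proof}
By Lemma \ref{haupt}, either both sides are empty or we may take $Y=X$. Simplicial groups are Kan complexes, so it suffices to show that every $X$ is $k$-good for every $k$. Assume this for $k-1$.

Triangulate $X$ compatibly with its colours, with vertices $1,\dots,N$. Send the barycentre of each simplex to the indicator vector of its vertex set, and extend linearly over the barycentric subdivision. This identifies $X$ with a union of faces of $I^N$, on whose open faces the colour is constant.

Let $r_1,\dots,r_N\in(0,1)$, and refine the colouring by all the signs of $x_i-r_i$. We claim that the result is conical. For each sign vector $s$ occurring in $X$, put
$$D_s=\{x\in X:\sign(x_i-r_i)\in\{s_i,0\}\text{ for all }i\}.$$
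Let $L_s\subset D_s$ be the set of points whose sign vector is not $s$. Let $v_s$ have $i$-th coordinate $0$, $r_i$ or $1$ according as $s_i$ is negative, zero or positive. An open ray from $v_s$ through a point of $D_s$ stays in one open face of the cube up to and including the point where it meets $L_s$. Hence $D_s=v_s*L_s$, with the required condition on colours. Ordering the $D_s$ by the number of nonzero entries of $s$ proves the claim.

By Lemma \ref{alex}, $X$ with these $N$ cuts is $k$-good, whatever $r_1,\dots,r_N$ are. Proposition \ref{cut} with $\rho=x_N$ shows that $X$ with only the first $N-1$ cuts is $k$-good, whatever $r_1,\dots,r_{N-1}$ are. Removing the other cuts in the same way, we find that $X$ is $k$-good.
\end{proof}

\section{Consequences of the comparison theorem}\label{s7}

We start with Grothendieck's statement. The superscript now names the structure.

\begin{cor}\label{cor:groth}
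Let $\cR'$ be an o-minimal expansion of an elementary extension of $\cR$. Let $X$ and $Y$ be locally closed coloured sets definable in $\cR$. Then
$$\Iso^{\cR}(X,Y)\longrightarrow\Iso^{\cR'}(X(R'),Y(R'))$$
is a homotopy equivalence.
\end{cor}
\begin{proof}
Pass to definable one-point compactifications, giving the new points a new colour. This does not change the simplicial sets, since a definable homeomorphism $\Delta^k\times X\to\Delta^k\times Y$ is definably proper. After triangulating, we may assume that $X$ and $Y$ are coloured polyhedra. If $\cR'$ is an expansion of $\cR$ on the same field, both sides are equivalent to $\Iso^{\PL}(X,Y)$ by Theorem \ref{teo:main}.

It remains to treat an elementary extension. A simplex over $R'$ whose boundary is defined over $R$ belongs to an $\cR$-definable family of simplices with that boundary. Partition the parameter set into cells on which this family is continuous. Inside its cell, join the given parameter by a path to a point over $R$. This deforms the simplex, relative to its boundary, to one defined over $R$.
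\end{proof}

Taking for $R$ the field of real algebraic numbers includes the smallest of the theories considered in \cite{Gr}. The next corollary answers Shiota's question. By Theorem \ref{teo:arc}, its hypothesis can be checked on arcs.

\begin{cor}\label{cor:bundles}
Let $E$ be a locally trivial family over a polyhedron $B$. Then $E$ is isomorphic over $B$ to a PL bundle, which is unique up to PL isomorphism over $B$. In particular, the map $E\to B$ is definably triangulable.
\end{cor}
\begin{proof}
We may assume that $B$ is connected and that the fibre $F$ is a coloured polyhedron. Fix an ordered triangulation of $B$. We choose continuous frames $f_\sigma$ over its closed simplices, by induction on dimension, so that $f_\tau^{-1}f_\sigma$ is PL over each face $\tau$ of $\sigma$. By Lemma \ref{simplex}a) there is some continuous frame $f$ over $\sigma$. The maps $f^{-1}f_\tau$ define a map from $\partial\sigma$ to $G^{\df}(F)/G^{\PL}(F)$. By Theorem \ref{teo:main} this Kan complex is contractible, so the map extends to a simplex $gG^{\PL}(F)$. Put $f_\sigma=fg$. Gluing the products $\sigma\times F$ along the PL transition maps gives the required bundle.

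For uniqueness, take a definable isomorphism over $B$ between two PL bundles. If it is PL over $\partial\sigma$, then by Theorem \ref{teo:main} it can be deformed over $\sigma$, relative to $\partial\sigma$, to a PL one. The deformation extends over each higher simplex $\sigma'$, because $\sigma'\times I$ retracts onto $(\sigma'\times\{0\})\cup(\partial\sigma'\times I)$. Induction on the skeleta finishes the proof.
\end{proof}

\begin{obs}
For a finite complex $K$, Theorem \ref{teo:main} and Corollary \ref{cor:groth} identify $G^{\df}(|K|)$, up to homotopy, with the classical PL group of its real realization. This holds for every $R$ and $\cR$: compare both sides with the semialgebraic group over the real algebraic numbers. In the same way, $G^{\df}(R^n)$ is equivalent to the PL group of the pointed $n$-sphere, and hence to Milnor's group $PL_n$ \cite{KL}. So the homotopy groups of $PL_n$ are those of the group of definable homeomorphisms of $R^n$, in every o-minimal expansion of a real closed field.
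\end{obs}

\begin{thebibliography}{99}

\bibitem{AJP} N. A'Campo, L. Ji and A. Papadopoulos, On Grothendieck's tame topology, in \emph{Handbook of Teichm\"uller theory}, Vol. VI, 2016; arXiv:1603.03016.

\bibitem{Ba} E. Baro, Normal triangulations in o-minimal structures, Journal of Symbolic Logic 75 (2010), 275--288. Numbering as in the arXiv version of October 2007.

\bibitem{BO} E. Baro and M. Otero, On o-minimal homotopy groups, Quarterly Journal of Mathematics 61 (2010), 275--289.

\bibitem{Con} R. Connelly, A new proof of Brown's collaring theorem, Proceedings of the American Mathematical Society 27 (1971), 180--182.

\bibitem{Cos} M. Coste, \emph{An introduction to o-minimal geometry}, Istituti Editoriali e Poligrafici Internazionali, Pisa, 2000.

\bibitem{vdD2} L. van den Dries, $T$-convexity and tame extensions II, Journal of Symbolic Logic 62 (1997), 14--34.

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, London Mathematical Society Lecture Note Series 248, Cambridge University Press, 1998.

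\bibitem{DH} E. Dyer and M.-E. Hamstrom, Completely regular mappings, Fundamenta Mathematicae 45 (1958), 103--118.

\bibitem{Gr} A. Grothendieck, Esquisse d'un programme (1984), in \emph{Geometric Galois actions 1}, London Mathematical Society Lecture Note Series 242, Cambridge University Press, 1997.

\bibitem{KL} N. H. Kuiper and R. K. Lashof, Microbundles and bundles I, Inventiones Mathematicae 1 (1966), 1--17.

\bibitem{MS} D. Marker and C. Steinhorn, Definable types in o-minimal theories, Journal of Symbolic Logic 59 (1994), 185--198.

\bibitem{Mn} N. Mn\"ev, Combinatorial fiber bundles and fragmentation of a fiberwise PL-homeomorphism, arXiv:0708.4039, 2007.

\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer-Verlag, 1972.

\bibitem{Sh2} M. Shiota, PL and differential topology in o-minimal structure, arXiv:1002.1508, 2010.

\bibitem{Sh1} M. Shiota, O-minimal Hauptvermutung for polyhedra I, Inventiones Mathematicae 196 (2014), 163--232.

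\bibitem{SY} M. Shiota and M. Yokoi, Triangulations of subanalytic sets and locally subanalytic manifolds, Transactions of the American Mathematical Society 286 (1984), 727--750.

\end{thebibliography}
\end{document}
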